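# Self-anchoring in homogeneous media: stable knots and knotted scroll waves in reaction-diffusion systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A scroll wave turns about a curve, and this curve can be knotted. Winfree's simulations suggested that such a knot may last indefinitely in a uniform medium. Rigorous anchoring results, such as those of Boily, LeBlanc and Matsui, rely instead on inhomogeneities that break the Euclidean symmetry.

In this article we prove that a homogeneous medium can build its own anchor, in the shape of any knot. For every knot and every non-split link, the FitzHugh–Nagumo system with a diffusing inhibitor has, on an open set of parameters, a stable localized steady state in $\mathbb R^3$ whose excited region is a tube of that type. Coupling to an oscillator gives an open set of homogeneous, isotropic four-species systems in which a scroll wave stays knotted for all time. No spectral hypothesis is assumed.

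## 1. Introduction

Rotating waves organize the activity of many chemical and biological media, heart muscle among them. In a thin layer they are spirals. In a thick one they are scrolls, and the center of rotation becomes a curve, the *filament*.

Barkley [3] traced the motion of spirals to Euclidean symmetry, and Sandstede, Scheel and Wulff [24] justified this with a center manifold reduction. LeBlanc and Wulff [15] showed that a small inhomogeneity can anchor a spiral. Boily, LeBlanc and Matsui [6] described anchoring by several inhomogeneities at once. In these last two works the anchor is written into the equations.

A filament has a topology as well as a position. Winfree and Strogatz [29] studied which knots and links can occur, and Fiedler and Mantel [11] determined how the type generically changes. Formal asymptotics predict that a filament moves under a tension, so that large loops shrink or expand [5, 13]. Nevertheless, long-lived knots appear in simulations [25, 28]. This raises a basic question: *can a homogeneous, isotropic reaction-diffusion medium hold a knot forever?*

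The closest rigorous results are the following. The Ginzburg–Landau equation has stable circulating states and vortex lines in specially shaped domains [18, 23]. Enciso and Peralta-Salas [10] constructed Allen–Cahn solutions with level sets of any compact topology, as small perturbations of the unstable state. Ren and Wei [22] found unknotted toroidal equilibria of a nonlocal interface problem. We know of no proof of stable knots for a homogeneous reaction-diffusion PDE.

Our model is the FitzHugh–Nagumo system
$$u_t=\varepsilon^2\Delta u+u(1-u)(u-a)-\varepsilon\beta v,\qquad v_t=\Delta v+u-v,\tag{1.1}$$
with $\varepsilon$ small and $a$ near $1/2$. Let $\mathcal K$ be any knot type, or more generally any non-split link type. We prove two statements.

- **(K1)** For an open set of $(\varepsilon,a,\beta)$, system (1.1) has a Lyapunov stable steady state in $\mathbb R^3$ that is close to $1$ in a tube of type $\mathcal K$ and close to $0$ outside it (Theorem 4.1).
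- **(K2)** In a large periodic box, this tube anchors a time-periodic scroll wave of an oscillator coupled to (1.1). The scroll stays knotted for all time under small changes of the initial data and of the kinetics (Theorem 5.1).

The knot is not encoded in the kinetics: any finite collection of link types coexists for the same parameters.

The mechanism is simple. We locate parameters at which a straight excited tube is stable and has zero energy per unit length. Nearby, a tube resists bending, repels itself, and has a small positive tension. A large loose knot then has too little energy to break or to pass through itself.

The interface energy we use, and the stability analysis of its simplest patterns, go back to [20, 21]. Goldstein, Muraki and Petrich [12] studied the competition between line tension and self-repulsion for planar patterns. Formal work on filament rigidity is in [9], and von der Mosel [19] minimized bending plus repulsion in knot classes. We also borrow the penalization method of [2] and the local minimizer principle of [14]. The main new ingredient is a lower bound for curved tubes that is uniform in their length and topology (Proposition 3.3).

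Our results have limits. The knots in (K1) are stationary, and the scrolls in (K2) need two further species. Persistence of the two-species scroll knots simulated in [25, 28] remains open. The admissible parameter set also depends on $\mathcal K$.

Section 2 reduces (1.1) to an interface energy, and Section 3 constructs knotted local minimizers of that energy. Sections 4 and 5 prove (K1) and (K2). Section 6 gives examples.

## 2. Reduction to the Interface Energy

The domain $\mathbb X$ is either $\mathbb R^3$ or the periodic box $(\mathbb R/\ell\mathbb Z)^3$. Let $G$ be the Green function of $1-\Delta$. On $\mathbb R^3$ it is $G(x)=e^{-|x|}/4\pi|x|$, and on the box it is the periodization of this function. In both cases $G>0$ and $\int G=1$.

A link type is *non-split* if no representative can be separated by a plane; every knot type is non-split. The diameter of such a link is at most its length, so links of bounded length fit in every large box. We write $T_r(\Gamma)$ for the $r$-neighborhood of a link $\Gamma$. Its *reach* is the largest $r$ such that every point of $T_r(\Gamma)$ has a unique nearest point on $\Gamma$.

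Set
$$a=\tfrac12-6\varepsilon\beta h,\qquad W(u)=\tfrac14u^2(1-u)^2,\qquad S(u)=3u^2-2u^3,$$
and define
$$\mathcal P(u)=\frac1\beta\int\Big(\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon\Big),\qquad \mathcal E(u)=\mathcal P(u)-h\int S(u)+\frac12\int u\,G*u .$$
With $\zeta=v-G*u$, system (1.1) reads
$$u_t=-\varepsilon\beta\,(\mathcal E'(u)+\zeta),\qquad \zeta_t=-(1-\Delta)\zeta-G*u_t .$$
It generates a local semiflow on $H^1\times H^1$. The following gradient-like property is of a known type; see [7].

**Proposition 2.1.** *If $\varepsilon\beta\le1/3$, then $\mathcal L=\mathcal E(u)+\frac12\|\zeta\|_{H^1}^2$ satisfies*
$$\dot{\mathcal L}\le-\tfrac12\big(\|u_t\|_{L^2}^2+\|(1-\Delta)\zeta\|_{L^2}^2\big).\tag{2.1}$$

**Proof:** We have $\dot{\mathcal L}=-(\varepsilon\beta)^{-1}\|u_t\|^2-2\langle\zeta,u_t\rangle-\|(1-\Delta)\zeta\|^2$. Now use $2|\langle\zeta,u_t\rangle|\le2\|u_t\|^2+\frac12\|(1-\Delta)\zeta\|^2$. $\square$

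Let $P$ denote perimeter. Since $\sqrt{2W}=|S'|/6\sqrt2$, the coarea formula gives
$$\mathcal P(u)\ge\sigma\int_0^1P(\{u>t\})\,dS(t),\qquad \sigma=\frac1{6\sqrt2\,\beta}.\tag{2.2}$$
This leads to the *interface energy*
$$E(\Omega)=\sigma P(\Omega)-h|\Omega|+\frac12\int_\Omega\int_\Omega G(x-x')\,dx\,dx'.$$

### 2.1. The Straight Tube

Take $\mathbb X=\mathbb R^3$. In terms of Bessel functions, Hankel's formula [27, §13.53] defines
$$p_j(t)=I_j(\sqrt t)K_j(\sqrt t)=\int_0^\infty\frac{xJ_j(x)^2}{x^2+t}\,dx .\tag{2.3}$$
Each $p_j$ is positive, decreasing and convex.

The cylinder of radius $R$ has potential $1-RK_1(R)I_0(r)$ inside and $RI_1(R)K_0(r)$ outside. Its energy $e(R)$ per unit length therefore satisfies
$$e(R)=2\pi\sigma R+\pi R^2\big(\tfrac12-h-I_1(R)K_1(R)\big),\qquad e'(R)=2\pi R\big(\sigma/R-h+RI_1(R)K_0(R)\big).$$
We have $e(1)=e'(1)=0$ exactly when $(\sigma,h)=(\sigma_0,h_0)$, where
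$$\sigma_0=I_1(1)\big(K_0(1)+K_1(1)\big)-\tfrac12\approx0.0781,\qquad h_0=\sigma_0+I_1(1)K_0(1)\approx0.3161 .$$
The corresponding value of $\beta$ is $\beta_0=1/(6\sqrt2\sigma_0)\approx1.509$. Let $E_0$ be the energy with these parameters, and let $Z=\{|y|<1\}\times\mathbb R$ be the unit cylinder.

The potential of $Z$ has radial derivative $-p_1(1)$ on $\partial Z$. Hence the second variation of $E_0$ under a radial displacement $\psi$ is
$$\int_{\partial Z}\Big(\sigma_0\big(|\nabla\psi|^2-\psi^2\big)-p_1(1)\psi^2\Big)+\int_{\partial Z}\int_{\partial Z}G(x-x')\psi(x)\psi(x').$$
On the mode $e^{i(j\theta+ks)}$ this form acts as multiplication by
$$\lambda_j(k)=\sigma_0(j^2+k^2-1)+p_{|j|}(1+k^2)-p_1(1).$$

**Lemma 2.2.** *There are $c,C>0$ such that $\lambda_j(k)\ge c(1+j^2+k^2)$ for $|j|\ne1$, and*
$$\frac{c\,k^4}{1+k^2}\le\lambda_{\pm1}(k)\le\frac{C\,k^4}{1+k^2}.$$

**Proof:** The recurrence relations and the Wronskian $I_0K_1+I_1K_0=1/x$ give $p_1'(1)=-\sigma_0$. By (2.3),
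$$\lambda_1(k)=p_1(1+k^2)-p_1(1)-k^2p_1'(1)=k^4\int_0^\infty\frac{xJ_1(x)^2\,dx}{(x^2+1)^2(x^2+1+k^2)},$$
which proves the second claim.

For the first claim it suffices to show that $\lambda_j(k)>0$. Tabulated values [1] give
$$0.0781<\sigma_0<0.0782,\qquad p_1(1)<0.3402,\qquad p_2(4)>0.174,$$
$$p_0(9/4)>0.3520,\qquad -0.0824<p_0'(9/4)<-0.0822 .$$
There are three cases.

- If $j^2+k^2\ge5.5$, then $\lambda_j\ge4.5\sigma_0-p_1(1)>0$.
- If $|j|=2$ and $k^2\le1.5$, then $\lambda_j\ge3\sigma_0+p_2(4)-p_1(1)>0$.
- If $j=0$ and $t=1+k^2\le6.5$, the tangent line to $p_0$ at $9/4$ gives $\lambda_0\ge0.0313-0.0043\,|t-9/4|>0$. $\square$

## 3. Analysis of the Interface Energy

### 3.1. Curved Tubes

In this subsection $\mathbb X=\mathbb R^3$, and the constants do not depend on the curve.

Let $\Gamma(s)$ be a closed $C^2$ curve of length $L$, parameterized by arclength. Choose a parallel normal frame $n=(n_1,n_2)$, so that $\Gamma''=\kappa\cdot n$ and $n_i'=-\kappa_i\Gamma'$ with $\kappa(s)\in\mathbb R^2$. Let $\phi(s,\theta)$ be a Lipschitz function on the unit normal bundle. We extend everything to $s\in\mathbb R$. Then $(\kappa,\phi)$ is $L$-periodic up to a fixed rotation, the holonomy of the frame.

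For $p=(y,s)\in Z$, with $y=|y|e_\theta$ and $e_\theta=(\cos\theta,\sin\theta)$, put
$$\Psi(p)=\Gamma(s)+(1+\phi(s,\theta))\,y\cdot n(s).$$
The image $\Omega$ of $\Psi$ is a *$\delta$-tube* if $\Psi$ is injective on the closure of one period, apart from the identification of its ends, and $|\kappa|+|\phi|+|\nabla\phi|\le\delta$. For a link we take a union of such tubes with disjoint closures. Set
$$N=\|\kappa\|_{L^2}^2+\|\phi\|_{H^1}^2,$$
computed over one period and summed over the components.

For a pair of points write $d=|\Psi(p)-\Psi(p')|$ and $d_0=|p-p'|$. We choose representatives with $|s-s'|\le L/2$, and put $d_0=\infty$ for points on different components. Define
$$\mathcal I_b=\iint_{d\le b\,d_0}G(d)\,dp\,dp'.$$
This measures the repulsion between strands that approach each other.

**Lemma 3.1.** *There is a quadratic form $Q(\kappa,\phi)$, given by the same integral formula for all curves, with $|Q|\le CN$, such that every $\delta$-tube with $\delta$ small satisfies*
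$$\tfrac14\mathcal I_{1/2}-C\delta N\le E_0(\Omega)-\tfrac12Q\le C\delta N+C\,\mathcal I_{0.9}.\tag{3.1}$$

**Proof:** The Jacobian of $\Psi$ is $\mathsf j=(1+\phi)^2(1-(1+\phi)\kappa\cdot y)=1+O(\delta)$. The interaction of distinct components is therefore accounted for by the terms $\mathcal I_b$, and we may treat a single component.

With $\varrho=1+\phi$, the area and volume densities in $(s,\theta)$ are
$$\sqrt{(1-\varrho\,\kappa\cdot e_\theta)^2(\varrho^2+\phi_\theta^2)+\varrho^2\phi_s^2}\qquad\text{and}\qquad \tfrac12\varrho^2-\tfrac13\varrho^3\,\kappa\cdot e_\theta .$$
Their second-order Taylor expansions have total error $O(\delta N)$.

For the double integral, let $\bar\kappa$ be the mean of $|\kappa|$ between $s$ and $s'$. Put
$$q=|\kappa(s)|+|\kappa(s')|+\bar\kappa+|\phi(p)|+|\phi(p')|+\frac{|\phi(p)y-\phi(p')y'|}{d_0},$$
and let $\bar q=(1+d_0)q$ and $\varpi=e^{-d_0/2}/d_0$. Then $q\le C\delta$. Write the difference quotient as an average of $\nabla(\phi y)$ along the segment from $p$ to $p'$, and apply Jensen's inequality. This gives
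$$\iint\varpi\,q^2\,dp\,dp'\le CN,\tag{3.2}$$
where $p$ ranges over one period and $p'$ over all of $Z$.

The rotation from the frame at $s$ to the frame at $s'$ solves a linear ODE with antisymmetric coefficients of size $|\kappa|$. Two Picard iterations show that, in the frame at $s$,
$$\Psi(p')-\Psi(p)=(p'-p)+b_1+b_2+b_3,\qquad |b_i|\le Cd_0\,\bar q^{\,i},\tag{3.3}$$
where $b_1$ is linear and $b_2$ is quadratic in $(\kappa,\phi)$.

Let $g=G(d)\,\mathsf j(p)\,\mathsf j(p')$, and let $g_0,g_1,g_2$ be its Taylor terms of degrees $0,1,2$ in $(\kappa,\phi)$. They satisfy $|g_i|\le C\bar q^{\,i}(1+d_0)^2e^{-d_0}/d_0$. Fix a small $c_0>0$.

- If $\bar q\le c_0$, then $d>0.9d_0$, and Taylor's theorem gives $|g-g_0-g_1-g_2|\le Cq^3\varpi$.
- If $\bar q>c_0$, then $|g_i|\le Cq^3\varpi$ for each $i$. Moreover $\frac12G(d)\le g\le2G(d)$, and $g\le Cq^3\varpi$ unless $d\le0.9d_0$.

Integrate over $|s-s'|\le L/2$ and use (3.2). Extending the integrals of the $g_i$ to all $p'\in Z$ costs at most $CLe^{-L/4}$. This is $O(\delta N)$, because Fenchel's inequality $\int|\kappa|\ge2\pi$ gives $L\ge2\pi/\delta$ and $N\ge4\pi^2/L$.

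The terms of degree zero sum to $Le(1)=0$. The terms of degree one form a linear functional that is invariant under rotations of the normal plane and translations in $s$. Averaging over these symmetries replaces $\kappa$ by $0$ and $\phi$ by its mean $\bar\phi$, so this functional equals $Le'(1)\bar\phi=0$. We define $\frac12Q$ to be the sum of the terms of degree two. $\square$

A sideways displacement of a tube can be recorded either in $\Gamma$ or in the first Fourier mode of $\phi$,
$$\xi(s)=\frac1\pi\int_0^{2\pi}\phi(s,\theta)\,e_\theta\,d\theta .$$
To remove this ambiguity, we call a tube *balanced* if $\kappa=-\xi$.

**Lemma 3.2.** *Balanced tubes satisfy $Q\ge cN$.*

**Proof:** First consider compactly supported data on the line, and write $Q_{\mathbb R}$ for the same form integrated over $s\in\mathbb R$. The expansion of Lemma 3.1 applies to infinite tubes, with $E_0$ understood as the integral of the energy per unit length. Since $e(1)=0$, for a compact perturbation of $Z$ this integral is the excess energy over $Z$, whichever center curve is used. In particular, $Q_{\mathbb R}(0,\cdot)$ is the second variation of Section 2.1.

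Let $Y(s)\in\mathbb R^2$ and $\phi$ be smooth and compactly supported. For small $t$, consider the tube with center curve $(tY(s),s)$ and radial function $t\phi$. Its curvature is $tY''+O(t^2)$. The same set is a radial graph over $Z$ with displacement $t(\phi+Y\cdot e_\theta)+O(t^2)$. Comparing the two expansions of its energy gives
$$Q_{\mathbb R}(Y'',\phi)=Q_{\mathbb R}(0,\phi+Y\cdot e_\theta).$$
Write $\phi=\xi\cdot e_\theta+\phi^\perp$. The functions $Y''$ are dense in $L^2$, so Lemma 2.2 and continuity give, for all $(\kappa,\phi)$,
$$Q_{\mathbb R}(\kappa,\phi)=Q_{\mathbb R}(0,\phi^\perp)+\pi\int\frac{\lambda_1(k)}{k^4}\,\big|\hat\kappa-k^2\hat\xi\big|^2\,dk ,$$
with the unitary Fourier transform. When $\kappa=-\xi$, the last integrand is at least $c(1+k^2)|\hat\xi|^2$. Hence $Q_{\mathbb R}\ge cN$ for balanced data on the line.

For a closed tube, multiply $(\kappa,\phi)$ by a cutoff in $s$ that retains $i$ periods. The result is still balanced. Since the kernel decays exponentially, its value of $Q_{\mathbb R}$ is $iQ+O(1)$. Let $i\to\infty$. $\square$

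The two lemmas give the key estimate.

**Proposition 3.3.** *There are $\delta_0,c>0$ such that every balanced $\delta_0$-tube, of any length and any link type, satisfies*
$$E_0(\Omega)\ge c\big(\|\kappa\|_{L^2}^2+\|\phi\|_{H^1}^2\big)+\tfrac14\mathcal I_{1/2}.$$

Balance can always be arranged by moving the center curve.

**Lemma 3.4.** *Let $\Omega$ be a $\delta$-tube with $C^1$ boundary about a smooth link $\Gamma$ of reach at least $10$, and suppose $|\kappa_s|\le\delta$. If $\delta$ is small, then $\Omega$ is a balanced $C\delta$-tube about a $C^2$ link isotopic to $\Gamma$.*

**Proof:** Let $x$ be a point near $\Gamma(s)$ and $\mathbf t$ a unit vector near $\Gamma'(s)$. The plane through $x$ normal to $\mathbf t$ cuts $\partial\Omega$ locally in a radial graph about $x$. Let $\Xi(x,\mathbf t)\in\mathbf t^\perp$ be the first Fourier mode of that graph. It is continuous in $(x,\mathbf t)$.

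We seek a curve $\tilde\Gamma=\Gamma+Y\cdot n$ whose curvature vector equals $-\Xi$. We have
$$\tilde\Gamma_s=(1-\kappa\cdot Y)\Gamma_s+Y_s\cdot n,$$
$$\tilde\Gamma_{ss}=\big(Y_{ss}+(1-\kappa\cdot Y)\kappa\big)\cdot n-(\kappa_s\cdot Y+2\kappa\cdot Y_s)\Gamma_s .$$
Comparison with a straight cylinder shows that the $n$-components of $\Xi$ are $-Y+O(\delta+|Y|^2+|Y_s|^2)$. The required condition is that $\tilde\Gamma_{ss}+|\tilde\Gamma_s|^2\Xi$ be parallel to $\tilde\Gamma_s$. Solved for $Y_{ss}$, it becomes
$$Y_{ss}-Y=\mathcal N(s,Y,Y_s),\qquad|\mathcal N|\le C(\delta+|Y|^2+|Y_s|^2),$$
with $\mathcal N$ continuous.

On sections of the normal bundle, $(1-\partial_s^2)^{-1}$ is convolution with $\frac12e^{-|s|}$. It maps $C^0$ compactly into $C^1$, with norm independent of $L$. Schauder's fixed point theorem gives a solution with $\|Y\|_{C^1}\le C\delta$, and this solution is $C^2$. The surface $\partial\Omega$ is then a radial graph of size $C\delta$ about $\tilde\Gamma$, and it is balanced by construction. Shrinking $Y$ to zero gives the isotopy. $\square$

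### 3.2. Knotted Minimizers

We now introduce a small tension $\tau>0$ by taking $\sigma=\sigma_0$ and $h=h_0-\tau$. On $\mathbb R^3$ this means $E=E_0+\tau|\Omega|$.

Call $F$ a *$\Lambda$-minimizer* if $P(F)\le P(F')+\Lambda|F\triangle F'|$ for all $F'$. We use three standard facts about these sets in dimension three [16, Part III].

- Their boundaries are $C^1$ surfaces.
- Small balls centered on $\partial F$ contain a definite fraction of $F$ and of its complement, uniformly for fixed $\Lambda$.
- If a sequence of them converges in $L^1_{\rm loc}$ to a smooth set, then the boundaries and normals converge locally uniformly.

**Theorem 3.5.** *Let $\mathcal K$ be a non-split link type and let $0<\eta<1$. Suppose that $\tau>0$ is small, and that $\mathbb X$ is $\mathbb R^3$ or a box that is large depending on $\tau$. Then there is a nonempty, translation-invariant family $\mathcal M$ of sets, compact in $L^1$ modulo translations, on which $E$ has a constant value $m$, with the following properties.*

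*(a) Each $\Omega\in\mathcal M$ satisfies $T_{1-\eta}(\Gamma)\subset\Omega\subset T_{1+\eta}(\Gamma)$ for a link $\Gamma$ of type $\mathcal K$. This link has reach at least $1/\eta$ and length between $C_{\mathcal K}^{-1}\tau^{-1/2}$ and $C_{\mathcal K}\tau^{-1/2}$.*

*(b) Let $D(F)=\inf_{\Omega\in\mathcal M}|F\triangle\Omega|$. There are $\Lambda_1,r_0>0$ such that, for each $0<r\le r_0$,*
$$\inf_F\big(E(F)+\Lambda_1|D(F)-r|\big)>m,\tag{3.4}$$
*where $F$ ranges over all sets of finite volume and perimeter.*

**Proof:** *Step 1: a constrained problem.* Fix a small absolute constant $\delta$, to be specified in Step 2. Let $\mathcal A$ consist of the sets $\Omega$ of finite perimeter with
$$T_{1-\delta}(\Gamma)\subset\Omega\subset T_{1+\delta}(\Gamma)$$
for some link $\Gamma$ of type $\mathcal K$, reach at least $1/\delta$ and length at most $1/\tau$. These links form a $C^1$-compact family modulo translations [8]. Hence the sublevel sets of $E$ in $\mathcal A$ are compact in $L^1$ modulo translations. Let $m=\min_{\mathcal A}E$, and let $\mathcal M$ be the set of minimizers.

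On the box, the periodic images add a nonnegative amount to the energy of each set in $\mathcal A$. We take $\ell$ so large that this amount is at most $\sqrt\tau$.

Dilate a fixed smooth representative of $\mathcal K$ by $\tau^{-1/2}$, and take its unit tube. This tube lies in $\mathcal A$, has $N\le C\sqrt\tau$, and has volume at most $C\tau^{-1/2}$. By (3.3) and embeddedness, pairs with $d\le0.9d_0$ satisfy $d\ge c\tau^{-1/2}$, so $\mathcal I_{0.9}$ is exponentially small. Lemma 3.1 gives
$$m\le C_{\mathcal K}\sqrt\tau .\tag{3.5}$$

*Step 2: minimizers are balanced tubes.* Let $\Omega\in\mathcal M$, with associated link $\Gamma$, and let $T$ be either of the sets $T_{1\pm\delta}(\Gamma)$. Its normal extends to a Lipschitz field of length at most one whose divergence is bounded by an absolute constant. The divergence theorem gives $P(T)\le P(F)+C|F\triangle T|$ for every $F$.

Combine this with $P(F\cap T)+P(F\cup T)\le P(F)+P(T)$. It follows that
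$$F'=\big(F\cup T_{1-\delta}(\Gamma)\big)\cap T_{1+\delta}(\Gamma)\in\mathcal A$$
satisfies $P(F')\le P(F)+C|F\triangle\Omega|$. The other two terms of $E$ are Lipschitz in $L^1$. Since $E(F')\ge m$, we obtain
$$E(F)\ge m-\Lambda_0|F\triangle\Omega|\qquad\text{for all }F,\tag{3.6}$$
with $\Lambda_0$ an absolute constant. In particular, $\Omega$ is a $\Lambda$-minimizer for an absolute $\Lambda$.

As $\delta\to0$, the set $\Omega$ converges to a straight unit cylinder near each point of $\Gamma$, after a rigid motion. By the facts quoted above, its boundary converges in $C^1$. Mollify $\Gamma$ at unit scale, so that $|\kappa|+|\kappa_s|\le C\delta$, and apply Lemma 3.4. For a small absolute $\delta$, the set $\Omega$ is a balanced $\delta_0$-tube about a link $\tilde\Gamma$ of type $\mathcal K$.

*Step 3: the constraint is inactive.* Proposition 3.3 and (3.5) give, for the data of this balanced tube,
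$$\|\kappa\|_{L^2}^2+\|\phi\|_{H^1}^2+\mathcal I_{1/2}+\tau|\Omega|\le C_{\mathcal K}\sqrt\tau .\tag{3.7}$$
The last term bounds the length of $\tilde\Gamma$ from above. The first term and Fenchel's inequality bound it from below. Since $\phi$ is Lipschitz and $\kappa=-\xi$, we also have
$$\|\kappa\|_\infty+\|\phi\|_\infty\le C\tau^{1/8}.$$

Next, the reach of $\tilde\Gamma$ tends to infinity as $\tau\to0$. Indeed, fix $R\ge10$ and suppose that some point $x$ within distance $R$ of $\tilde\Gamma$ has two nearest points. For small $\tau$ we have $|\kappa|\le1/20R$. Then $|x-\tilde\Gamma(s)|^2$ is strictly convex along any arc of length $10R$ issuing from either point. The two points therefore lie on different components, or are more than $10R$ apart along the curve. They are at most $2R$ apart in space, so $\mathcal I_{1/2}\ge c\,G(2R+4)$. This contradicts (3.7) for small $\tau$.

This proves (a). It also shows, using $\tilde\Gamma$ in the definition of $\mathcal A$, that for small $\tau$
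$$F\in\mathcal A\quad\text{whenever }F\triangle\Omega\text{ lies within distance }\delta/2\text{ of }\partial\Omega .\tag{3.8}$$

*Step 4: the barrier.* Put $\Lambda_1=2\Lambda_0$ and $E_r=E+\Lambda_1|D-r|$. Let $F$ minimize $E_r$ among subsets of a ball $B$ containing an element of $\mathcal M$. On the box, minimize among all sets.

Then $E_r(F)\le m+\Lambda_1r$, and (3.6) yields $D(F)\le4r$. Intersection with a ball does not increase perimeter, so $F$ is a $\Lambda$-minimizer with $\Lambda$ independent of $B$ and $r$. For small $r$, the density estimates force $F$ to agree with some $\Omega\in\mathcal M$ outside the $\delta/2$-neighborhood of $\partial\Omega$. By (3.8), $F\in\mathcal A$.

Thus $E_r(F)\ge\min_{\mathcal A}E_r$. This minimum is attained, and it exceeds $m$: on $\mathcal A$ we have $E\ge m$, with equality only where $D=0$. It does not depend on $B$, and (3.4) follows by letting $B$ exhaust $\mathbb R^3$. $\square$

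## 4. Stable Knots in the FitzHugh–Nagumo System

We now transfer the barrier (3.4) to (1.1).

**Theorem 4.1.** *Let $\mathcal K$ be a non-split link type and let $0<\eta<1/10$. Fix any sufficiently small $\tau>0$, and let $\mathbb X$ be $\mathbb R^3$ or a sufficiently large box. There is $\varepsilon_0>0$ such that, whenever $\varepsilon>0$,*
$$\varepsilon+|\beta-\beta_0|+|h-h_0+\tau|<\varepsilon_0\qquad\text{and}\qquad a=\tfrac12-6\varepsilon\beta h,$$
*system (1.1) has a steady state $(u_*,v_*)\in H^2\times H^2$ with the following properties.*

*(a) There is a link $\Gamma$ of type $\mathcal K$ and reach at least $1/\eta$ such that*
$$|u_*-1|<\eta\ \text{ on }T_{1-\eta}(\Gamma),\qquad|u_*|<\eta\ \text{ outside }T_{1+\eta}(\Gamma).\tag{4.1}$$

*(b) The steady state is Lyapunov stable in $H^1\times H^1$.*

*(c) Every solution starting close enough to it converges to a steady state that also satisfies (a) and (b).*

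**Proof:** Apply Theorem 3.5 with $\eta/2$. Below, $o(1)$ refers to the limit $(\varepsilon,\beta,h)\to(0,\beta_0,h_0-\tau)$. Extend $D$ to functions by
$$D(u)=\inf_{\Omega\in\mathcal M}\|u-1_\Omega\|_{L^2}^2 .$$
Let $\mathcal B=\{u\in H^1:D(u)\le r_1\}$, where $r_1\le r_0$ is small, and let $m_\varepsilon=\inf_{\mathcal B}\mathcal E$.

*Step 1: the barrier persists.* Modica's recovery sequence [17] for an element of $\mathcal M$ gives $m_\varepsilon\le m+o(1)$.

Let $u\in\mathcal B$ with $\mathcal E(u)\le m+1$. Since $|S(u)|\le C(u^2+W(u))$, we have $\mathcal P(u)\le C$. Put $\Omega_t=\{u>t\}$. For every real $u$,
$$\int_0^1|u-1_{\{u>t\}}|^2\,dS(t)+\Big|S(u)-\int_0^11_{\{u>t\}}\,dS(t)\Big|\le CW(u).$$
Integrating in space gives
$$\int_0^1\|u-1_{\Omega_t}\|_{L^2}^2\,dS(t)=O(\varepsilon),\qquad\int S(u)=\int_0^1|\Omega_t|\,dS(t)+O(\varepsilon).$$
The measure $dS$ is a probability measure on $[0,1]$. Hence (2.2) implies, for fixed $r\le r_0$,
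$$\mathcal E(u)+\Lambda_1|D(u)-r|\ge\int_0^1E_r(\Omega_t)\,dS(t)-o(1)\ge\inf E_r-o(1).$$
By (3.4), functions in $\mathcal B$ with $\mathcal E(u)\le m+o(1)$ must satisfy $D(u)=o(1)$. Letting $r\to0$ then shows that $m_\varepsilon=m+o(1)$.

*Step 2: compactness.* Suppose $\|w\|_{L^2}^2\le5r_1$, and let $V=|\{w>3/4\}|$, so that $V\le Cr_1$. By (2.2) and the isoperimetric inequality, $\mathcal P(w)\ge cV^{2/3}$. Also,
$$\int S(w)+\int w^2\le C\int W(w)+CV\le C\big(\varepsilon+r_1^{1/3}\big)\mathcal P(w).$$
For small $r_1$ and $\varepsilon$ we conclude that
$$\mathcal E(w)\ge\tfrac12\mathcal P(w)\ge c_\varepsilon\|w\|_{H^1}^2 .\tag{4.2}$$

Now fix the parameters and take a minimizing sequence $u_i$ in $\mathcal B$. It is bounded in $H^1$. After translating and passing to a subsequence, the nearest elements of $\mathcal M$ converge, and $u_i$ converges weakly and almost everywhere to some $u\in\mathcal B$. The Brezis–Lieb lemma gives
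$$\mathcal E(u_i)-\mathcal E(u)-\mathcal E(u_i-u)\to0 .$$
Estimate (4.2) applies to $u_i-u$. So $u$ is a minimizer, and $u_i\to u$ in $H^1$.

The set $\mathcal M_\varepsilon$ of minimizers is therefore nonempty and compact modulo translations, and every minimizing sequence approaches it. By Step 1 it lies in the interior of $\mathcal B$. Each $u_*\in\mathcal M_\varepsilon$ thus gives a steady state $(u_*,G*u_*)$. Elliptic regularity makes $\mathcal M_\varepsilon$ compact in $H^2$ modulo translations.

*Step 3: shape.* Take any sequence of such minimizers along which the parameters tend to their limit. After translating and passing to a subsequence, $u_*\to1_\Omega$ in $L^2$ for some $\Omega\in\mathcal M$. Since $m_\varepsilon\to m$, we have $\mathcal P(u_*)\to\sigma_0P(\Omega)$. By local lower semicontinuity [17], the part of $\mathcal P(u_*)$ outside any neighborhood of $\partial\Omega$ tends to zero.

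Because $G\in L^2$, the function $v_*=G*u_*$ is uniformly bounded. The maximum principle then bounds $u_*$, and so $v_*$ is bounded in $C^1$. Substitute
$$u_*=\tfrac{1+a}3+bw,\qquad b^2=\tfrac13(1-a+a^2),\qquad\varepsilon'=\varepsilon/b .$$
The steady equation becomes
$$-\varepsilon'\Delta w+(w^3-w)/\varepsilon'=f,$$
with $f$ bounded in $C^1$.

For uniformly bounded solutions of such equations, vanishing of the Allen–Cahn energy on a ball implies $|w|\to1$ locally uniformly in that ball [26]. Apply this to balls at a fixed positive distance from $\partial\Omega$, with centers allowed to vary along the sequence. We find that $u_*-1_\Omega\to0$ uniformly away from $\partial\Omega$. Hence, for small $\varepsilon_0$, every element of $\mathcal M_\varepsilon$ satisfies (4.1), indeed with a margin.

*Step 4: dynamics.* By Step 2, the sets $\{u\in\mathcal B,\ \mathcal L<m_\varepsilon+\gamma\}$ shrink to $\{(u,G*u):u\in\mathcal M_\varepsilon\}$ in $H^1\times H^1$ as $\gamma\to0$. For small $\gamma$ they avoid the boundary of $\mathcal B$. By (2.1) they are forward invariant, and solutions in them are global.

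The functional $\mathcal E$ is a polynomial on $H^1$. Its Hessian at a minimizer is a coercive form plus a compact one. The Łojasiewicz–Simon inequality [30] therefore gives $\vartheta\in(0,\frac12]$ such that
$$|\mathcal E(u)-m_\varepsilon|^{1-\vartheta}\le C\|\mathcal E'(u)\|_{H^{-1}}$$
near $\mathcal M_\varepsilon$, uniformly by compactness. Along a solution this implies
$$(\mathcal L-m_\varepsilon)^{1-\vartheta}\le C\big(\|u_t\|_{L^2}+\|(1-\Delta)\zeta\|_{L^2}\big).$$
Together with (2.1), it follows that $\mathcal L\to m_\varepsilon$ and
$$\int_0^\infty\|u_t\|_{L^2}\,dt\le C\big(\mathcal L(0)-m_\varepsilon\big)^\vartheta .$$
So $u(t)$ stays $L^2$-close to its initial value and converges in $L^2$. It also stays $H^1$-close to $\mathcal M_\varepsilon$, and its distance to that set tends to zero. Since $\mathcal M_\varepsilon$ is bounded in $H^2$, interpolation gives (b) and (c). $\square$

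## 5. Anchoring of Scroll Waves

Let $\mathbb X$ be a large box, and fix parameters as in Theorem 4.1. Choose a smooth function $\rho:\mathbb R\to[0,1]$ with $\rho=1$ on $(-\infty,\frac14]$ and $\rho=0$ on $[\frac34,\infty)$. We add a complex oscillator $A$ that is quenched where the medium is excited:
$$\begin{aligned}u_t&=\varepsilon^2\Delta u+u(1-u)(u-a)-\varepsilon\beta v-\mu\,\rho(u)\rho'(u)\big(\rho(u)^2-|A|^2\big),\\ v_t&=\Delta v+u-v,\\ A_t&=\nu^2\Delta A+\big(\rho(u)^2-|A|^2+i\omega\big)A .\end{aligned}\tag{5.1}$$
This is a homogeneous, isotropic system for four real species.

We say that a state *carries a scroll of type $\mathcal K$* if, for some link $\Gamma$ of type $\mathcal K$ and reach at least $10$:

- $u>3/4$ on $T_{1/2}(\Gamma)$, and $|u|<1/4$ outside $T_{3/2}(\Gamma)$;
- $|A|>1/2$ outside $T_2(\Gamma)$;
- $A/|A|$ has degree $\pm1$ on the meridians of each component of $T_2(\Gamma)$.

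The phase singularities are then confined to the knotted tube and meet every cross-section of it. Multiplication of $A$ by $e^{i\omega t}$ sweeps the wave fronts around the tube.

**Theorem 5.1.** *Let $\omega\ne0$. For $\nu>0$ small, and then $\mu>0$ small, the following statements hold.*

*(a) System (5.1) has a nonempty compact family $\mathcal Z$ of time-periodic solutions $(u(x),v(x),e^{i\omega t}A(x))$, each carrying a scroll of type $\mathcal K$.*

*(b) For every $\eta'>0$ there are $\gamma>0$ and an $H^2$-neighborhood of $\mathcal Z$ with this property. Add to the kinetics any smooth $g:\mathbb R^4\to\mathbb R^4$ with $\|g\|_{C^1}<\gamma$. Then every solution starting in the neighborhood is global and carries a scroll of type $\mathcal K$ for all $t\ge0$. On each time interval of length $2\pi/|\omega|$, it is uniformly within $\eta'$ of a solution in $\mathcal Z$.*

**Proof:** Set $\alpha=\mu\nu^2/\varepsilon\beta$ and
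$$\mathcal F=\int\Big(\frac12|\nabla A|^2+\frac1{4\nu^2}\big(\rho(u)^2-|A|^2\big)^2\Big),\qquad\mathcal G=\mathcal L+\alpha\mathcal F .$$
The computation of Proposition 2.1 gives
$$\dot{\mathcal G}\le-\tfrac12\big(\|u_t\|^2+\|(1-\Delta)\zeta\|^2\big)-\alpha\nu^{-2}\|A_t-i\omega A\|^2 .\tag{5.2}$$
So $\mathcal G$ decreases strictly except at its critical points, and these give solutions of the form in (a).

*Step 1: separating the winding classes.* We adapt an idea of Rubinstein and Sternberg [23]. Take $u_*\in\mathcal M_\varepsilon$ with link $\Gamma$. Half the solid angle subtended by a Seifert surface gives a smooth $S^1$-valued map off $\Gamma$, of degree $\pm1$ on each meridian. Its phase is single-valued outside a ball containing $\Gamma$, so it can be made constant near the sides of the box. Call the resulting map $e^{i\Theta}$. The state $(u_*,G*u_*,\rho(u_*)e^{i\Theta})$ has $\mathcal G=m_\varepsilon+\alpha C_1$, with $C_1>0$ independent of $\nu$ and $\mu$.

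Consider the set
$$\mathcal Y=\big\{(u,A):u\in\mathcal M_\varepsilon,\ |A|=\rho(u),\ \|\nabla A\|_{L^2}^2\le4C_1\big\},$$
which is compact in $L^2$. For $(u,A)\in\mathcal Y$, the map $A$ is $S^1$-valued and $H^1$ outside $T_{3/2}(\Gamma)$. The form $\operatorname{Im}(\bar A\,dA)$ is closed there and has periods in $2\pi\mathbb Z$. Thus $A$ has a degree around each component.

Up to sign, these degrees do not depend on the choice of $\Gamma$ in (4.1), since any two choices are small normal graphs over each other. Each degree is the integral of $\operatorname{Im}(\bar A\nabla A)$ against a fixed smooth field supported in $T_3(\Gamma)\setminus T_2(\Gamma)$. Hence the degrees are locally constant on $\mathcal Y$. The subset $\mathcal Y_1$ on which they all equal $\pm1$ is therefore at positive $L^2$-distance from the rest of $\mathcal Y$.

Choose $r$ less than half that distance, and so small that the $r$-neighborhood of $\mathcal M_\varepsilon$ in $L^2$ lies in the interior of $\mathcal B$. Define
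$$\mathcal O=\big\{(u,v,A)\in H^1:\ \mathcal G<m_\varepsilon+2\alpha C_1,\ \operatorname{dist}_{L^2}((u,A),\mathcal Y_1)<r\big\}.$$
On $\mathcal O$ we have $\mathcal L<m_\varepsilon+2\alpha C_1$ and $\mathcal F<2C_1$. By Step 2 of Section 4 and Rellich's theorem, the states of $\mathcal O$ approach $\mathcal Y$ uniformly in $L^2$ as $\nu,\mu\to0$. They therefore lie within $r/2$ of $\mathcal Y_1$ when $\nu$ and $\mu$ are small. Thus $\mathcal O$ is nonempty, open, bounded and forward invariant.

*Step 2: periodic solutions.* The direct method gives a nonempty compact set $\mathcal Z$ of minimizers of $\mathcal G$ in $\mathcal O$. Minimizing sequences approach it in $H^1$.

At a minimizer, $\zeta=0$, and $|A|\le1$ by the maximum principle. The component $u$ is $H^1$-close to $\mathcal M_\varepsilon$ and solves the steady equation of (1.1) up to a term $O(\mu)$. So it is uniformly close to $\mathcal M_\varepsilon$, and $\rho(u)=1$ outside $T_{3/2}(\Gamma)$. There $A$ solves
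$$\nu^2\Delta A+(1-|A|^2)A=0$$
with Ginzburg–Landau energy at most $2C_1$.

The $\eta$-ellipticity theorem [4] states that solutions whose energy on a fixed ball is $o(|\log\nu|)$ have modulus tending to $1$ at its center. Hence $|A|\to1$ uniformly outside $T_2(\Gamma)$ as $\nu\to0$. The degrees are $\pm1$, because the state approaches $\mathcal Y_1$ in $L^2$ with bounded gradient. This proves (a).

*Step 3: robustness.* The gradient of $\mathcal G$ is a smooth Fredholm map from $H^2$ to $L^2$. Lyapunov–Schmidt reduction and Sard's theorem show that the critical values of $\mathcal G$ have measure zero. Choose a regular value $c$ slightly above the minimum. Then $\mathcal O_c=\mathcal O\cap\{\mathcal G<c\}$ is an arbitrarily small $H^1$-neighborhood of $\mathcal Z$.

Let $\Phi_t$ be the semiflow of (5.1). By parabolic smoothing, the closure $K$ of $\Phi_1(\mathcal O_c)$ is compact. Since $c$ is a regular value, (5.2) shows that $\Phi_1(K)$ is a compact subset of $\mathcal O_c$. So $\Phi_2(\mathcal O_c)$ lies at positive distance from the complement of $\mathcal O_c$.

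Adding $g$ changes the flow on $[0,2]$ by $O(\gamma)$ in $H^1$, uniformly on $\mathcal O_c$. For small $\gamma$, the perturbed time-2 map therefore sends $\mathcal O_c$ into itself. Perturbed solutions are global and remain $H^1$-close to $\mathcal Z$.

Smoothing and continuous dependence turn this into uniform closeness to a solution in $\mathcal Z$ on each interval $[t,t+2\pi/|\omega|]$ with $t\ge1$. For $t\le1$ the same follows from $H^2$-closeness of the initial data. Carrying a scroll of type $\mathcal K$ is an open condition in the uniform norm, and (b) follows. $\square$

## 6. Examples

**Coexisting knots.** The point $(\beta_0,h_0)$ does not depend on $\mathcal K$. Given finitely many non-split link types, we may choose $\tau$ and then $\varepsilon_0$ to suit all of them. For instance, a single FitzHugh–Nagumo medium supports a stable ring, a stable trefoil and stable Borromean rings, together with every knot of at most a prescribed number of crossings. Each has tube radius close to $1$ and length of order $\tau^{-1/2}$.

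**Kinetics without special structure.** The solutions in Theorem 5.1(b) stay in a bounded set of concentrations, so only the values of $g$ near that set matter. The theorem therefore covers a small amplitude-dependent frequency $iq|A|^2A$, as in the complex Ginzburg–Landau equation. It also covers small terms that destroy the phase symmetry and the Lyapunov function. The persistent knotted scrolls thus occur in an open set of homogeneous reaction-diffusion systems.
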